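\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\usepackage{bm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{\bm{u}}
\newcommand{\vv}{\bm{v}}
\newcommand{\vc}{\bm{c}}
\newcommand{\vm}{\bm{m}}
\newcommand{\vn}{\bm{n}}
\newcommand{\vw}{\bm{w}}
\newcommand{\vU}{\bm{U}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Del}{\Delta_x}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dS}{\,{\rm d}S}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\intO}[1]{\int_{\Omega_n} #1 \dx}
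\newcommand{\intR}[1]{\int_{R^d} #1 \dx}

\begin{document}

\title{On forward self--similar solutions to the compressible Navier--Stokes system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the isentropic Navier--Stokes system in $R^d$, $d=2,3$, with constant viscosities and an arbitrary adiabatic exponent $\gamma>1$. We show that scale invariant initial data of any size, and with no rotational symmetry, give rise to a global self--similar weak solution satisfying the local energy inequality. This is a compressible counterpart of the theorem of Jia and \v Sver\'ak. If $d=2$, or if $d=3$ and $\gamma>3$, the initial density may be any bounded measurable function of the angle, so that jumps and vacuum sectors are allowed. If $d=3$ and $\gamma\le 3$, we assume that the initial acceleration is bounded on the unit sphere. The mass and the energy of the solutions are infinite. The estimates come from a truncation of the energy by means of the renormalized equation of continuity.
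\end{abstract}

\section{Introduction}
\label{i}

Forward self--similar solutions describe how a viscous fluid resolves a scale invariant singularity of its initial state. For the incompressible Navier--Stokes system in $R^3$, Jia and \v Sver\'ak \cite{JS} proved that every solenoidal $(-1)$--homogeneous datum which is locally H\"older continuous off the origin generates such a solution, however large it is. Other constructions were found by Korobkov and Tsai \cite{KT} and by Bradshaw and Tsai \cite{BT}. Our aim is to solve the same problem for compressible fluids.

\subsection{Navier--Stokes system}

The density $\vr=\vr(t,x)$ and the velocity $\vu=\vu(t,x)$ of an isentropic viscous gas satisfy
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0, \label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\Grad p(\vr)&=\Div\bS(\Grad\vu) \label{i2}
\end{align}
for $t>0$, $x\in R^d$, $d=2,3$. Here
\[
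p(\vr)=\vr^\gamma,\qquad
\bS(\Grad\vu)=\mu\Big(\Grad\vu+\Grad\vu^t-\frac2d\Div\vu\,\mathbb I\Big)+\eta\,\Div\vu\,\mathbb I,
\]
with constants $\gamma>1$, $\mu>0$, $\eta\ge0$. The system is invariant under the scaling
\begin{equation}\label{i3}
\vr\mapsto\lambda^{\frac1\gamma}\vr(\lambda t,\lambda^\beta x),\qquad
\vu\mapsto\lambda^{1-\beta}\vu(\lambda t,\lambda^\beta x),\qquad
\beta=\frac{\gamma+1}{2\gamma},\quad\lambda>0.
\end{equation}
A solution left unchanged by \eqref{i3} is called \emph{self--similar}. The scale invariant initial data are
\begin{equation}\label{i4}
\vr_0(x)=|x|^{-\frac2{\gamma+1}}\,r\Big(\frac x{|x|}\Big),\qquad
\vu_0(x)=|x|^{-\frac{\gamma-1}{\gamma+1}}\,\vw\Big(\frac x{|x|}\Big),
\end{equation}
where $r$, $\vw$ are functions on the unit sphere $S$.

\subsection{Self--similar solutions}

Do the data \eqref{i4} generate a self--similar solution? Little seems to be known. Guo and Jiang \cite{GJ} proved non--existence results for the one--dimensional isothermal system. The closest positive result we know is due to Germain and Iwabuchi \cite{GI}, who constructed radially symmetric expanders for heat conducting gases under smallness conditions. We are not aware of any existence theorem for large data, or for data without rotational symmetry. The theory of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} does not give an answer. It requires $\gamma>d/2$ and finite energy, and it provides no uniqueness from which self--similarity could be deduced.

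We obtain a positive answer for every $\gamma>1$. In particular, we cover the values $\gamma=5/3$ and $\gamma=7/5$ in three dimensions.

The main obstacle is that the density vanishes at infinity, but so slowly that the energy is infinite. We remove it by an idea of Chiodaroli and Feireisl \cite{CF}. In their study of the long time behaviour of heat conducting fluids, the ballistic energy is not bounded below because of the regions of small density. They subtract from it the renormalized quantity associated with the cut--off $\min\{\vr,k\}$. The result is non--negative, and the only price is the integral of $\min\{\vr,k\}\Div\vu$. This term is absorbed by the viscous dissipation, since the cut--off is square integrable.

In our problem the regions of small density make the energy infinite, and we discard their contribution in the same way. The price is now the integral of $\min\{p(\vr),k\}\Div\vu$. To respect the scaling, we let the level depend on the position, $k\approx|x|^{-\frac{2\gamma}{\gamma+1}}$. This function is not integrable at infinity, but it is square integrable exactly when $d=2$, or $d=3$ and $\gamma>3$. In these cases no regularity of $r$ is needed. In the remaining case we cut off from both sides at the same level, and the functional reduces to the relative energy, cf.\ Feireisl, Jin and Novotn\'y \cite{FJN}.

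Several other tools are borrowed. The subtraction of a reference velocity which is small far from the origin follows \cite{BT}. The regularization of the inflow condition is that of Chang, Jin and Novotn\'y \cite{CJN}. The weighted pressure estimates come from the theory of steady flows, see Frehse, Goj and Steinhauer \cite{FGS}, Jiang and Zhou \cite{JZ}, and Plotnikov and Weigant \cite{PW}. The local part of the compactness argument is due to Lions \cite{Lions} and Feireisl \cite{Fei}. We have to supplement it by showing that no oscillations of the density enter from infinity.

Section \ref{W} lists the hypotheses and defines the solutions, and Section \ref{M} states the theorem. Approximate profiles are constructed and estimated in Section \ref{D}. Their compactness is shown in Section \ref{P}, and the proof is finished in Section \ref{L}. Section \ref{C} indicates what remains open.

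\section{Principal hypotheses, weak solutions}
\label{W}

We write $\Omega_L=\{|x|<L\}$ and
\[
P(\vr)=\frac{\vr^\gamma}{\gamma-1},\qquad E=\frac12\vr|\vu|^2+P(\vr).
\]

\subsection{Initial data}

We always suppose that
\begin{equation}\label{w1}
r\in L^\infty(S),\quad r\ge0,\quad\int_S r\dS>0,\quad\vw\in W^{1,\infty}(S;R^d),
\end{equation}
and that one of the following alternatives holds.
\begin{itemize}
\item[(A)] Either $d=2$ and $\gamma>1$, or $d=3$ and $\gamma>3$.
\item[(B)] $d=3$, $1<\gamma\le3$, $r^{\gamma-1}\in W^{1,\infty}(S)$, $\vw\in W^{2,\infty}(S;R^3)$, and there is a constant $C$ such that $|\Div\bS(\Grad\vu_0)|\le Cr$ a.e.\ on $S$.
\end{itemize}
Hypothesis (B) says that the pressure force and the viscous force per unit mass are bounded on $S$. It holds for every strictly positive Lipschitz $r$ and every $\vw\in W^{2,\infty}$. It also allows vacuum, for example $r^{\gamma-1}=(x_3)_+$, $\vw=0$.

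\subsection{Weak solutions}

\begin{Definition}\label{DW}
A pair $(\vr,\vu)$ is a \emph{suitable weak solution} with the initial data $(\vr_0,\vu_0)$ if the following holds.
\begin{itemize}
\item $\vr\ge0$, and for all $T,L>0$ we have $E\in L^\infty(0,T;L^1(\Omega_L))$, $\vu\in L^2(0,T;W^{1,2}(\Omega_L;R^d))$. Moreover $E|\vu|\in L^1_{\rm loc}((0,\infty)\times R^d)$.
\item The equations \eqref{i1}, \eqref{i2} hold in $\mathcal D'((0,\infty)\times R^d)$. So does
\[
\partial_tB(\vr)+\Div(B(\vr)\vu)+(\vr B'(\vr)-B(\vr))\Div\vu=0
\]
for every $B\in C^1[0,\infty)$ whose derivative has compact support.
\item The local energy inequality
\[
\partial_tE+\Div\big((E+p(\vr))\vu-\bS(\Grad\vu)\vu\big)+\bS(\Grad\vu):\Grad\vu\le0
\]
holds in $\mathcal D'((0,\infty)\times R^d)$.
\item $\vr(t,\cdot)\to\vr_0$ in $L^\gamma_{\rm loc}(R^d)$ and $\vr|\vu-\vu_0|^2(t,\cdot)\to0$ in $L^1_{\rm loc}(R^d)$ as $t\to0$.
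\end{itemize}
\end{Definition}

\subsection{Profile equations}

A self--similar solution is determined by its \emph{profile} at the time $t=1$, for which we use the same letters:
\begin{equation}\label{w2}
\vr(t,x)=t^{-\frac1\gamma}\vr(t^{-\beta}x),\qquad\vu(t,x)=t^{\beta-1}\vu(t^{-\beta}x).
\end{equation}
We set
\[
\vc=\vu-\beta x,\qquad a=d\beta-\frac1\gamma>0,\qquad b=d\beta-1>0,
\]
and note the identity $1/\gamma=2\beta-1$, which will be used without comment. Under the change of variables \eqref{w2}, the equations and the inequality of Definition \ref{DW} become
\begin{align}
\Div(\vr\vc)+a\vr&=0,\label{w3}\\
\Div(\vr\vu\otimes\vc)+(a+\beta-1)\vr\vu+\Grad p(\vr)&=\Div\bS(\Grad\vu),\label{w4}\\
\Div(B(\vr)\vc)+(\vr B'(\vr)-B(\vr))\Div\vc+a\vr B'(\vr)&=0,\label{w5}\\
\Div\big(E\vc+p(\vr)\vu-\bS(\Grad\vu)\vu\big)+bE+\bS(\Grad\vu):\Grad\vu&\le0\label{w6}
\end{align}
in $\mathcal D'(R^d)$. For the renormalized equation, one applies \eqref{w5} to $z\mapsto B(t^{-1/\gamma}z)$ for each $t$.

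\section{Main result}
\label{M}

\begin{mdframed}
\begin{Theorem}[{\bf Self--similar solutions with large data}]\label{MT}
Let $\mu>0$, $\eta\ge0$. Let $(\vr_0,\vu_0)$ be given by \eqref{i4}, where $r$, $\vw$ satisfy \eqref{w1} and either {\rm (A)} or {\rm (B)}.

Then the system \eqref{i1}, \eqref{i2} admits a self--similar suitable weak solution in $(0,\infty)\times R^d$ with the initial data $(\vr_0,\vu_0)$. Moreover, there is a constant $C$ such that
\begin{equation}\label{m1}
\intR{\Big[\vr|\vu-\vu_0|^2+\Big(\vr-C|x|^{-\frac2{\gamma+1}}\Big)_+^\gamma\Big](t,\cdot)}\le C\,t^{d\beta-1}
\quad\mbox{for all } t>0.
\end{equation}
\end{Theorem}
\end{mdframed}

No smallness is required of $r$ or $\vw$. The proof occupies Sections \ref{D}--\ref{L}, where all functions depend on $x$ only unless stated otherwise.

\section{Uniform bounds}
\label{D}

We approximate the profile on the balls $\Omega_n$, $n\to\infty$. The notation $f\lesssim g$ means $f\le Cg$ with $C$ independent of $n$.

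\subsection{Truncated energy}
\label{D1}

We first regularize the data. In case (A) we take smooth $r_n>0$ and $\vw_n$ such that $r_n\to r$ in $L^1(S)$, $\vw_n\to\vw$ uniformly, and $\|r_n\|_{L^\infty}+\|\vw_n\|_{W^{1,\infty}}\lesssim1$. In case (B) we put $r_n^{\gamma-1}=r^{\gamma-1}+1/n$ and $\vw_n=\vw$. Let $\vr_{0,n}$, $\vu_{0,n}$ be the corresponding data \eqref{i4}, and fix $M\ge1$ with $r_n\le M/2$.

Let $R\ge1$ be a large parameter. Until $R$ is fixed in Section \ref{D3}, the implicit constants are independent of it. We introduce the weights
\[
\Pi(x)=\max\{|x|,R\}^{-\frac1\beta},\qquad\vr_*=\Pi^{\frac1\gamma}\le1,
\]
which represent the size of the initial pressure and density. Observe that
\begin{equation}\label{d1}
\Pi\le R^{-\frac1\beta},\qquad\Pi^s\in L^1(R^d)\ \mbox{ if and only if }\ s>d\beta.
\end{equation}
Thus $\Pi^3$ is always integrable, and $\Pi^2$ is integrable in case (A).

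Let $\chi=\chi_1(x/R)$, where $\chi_1$ is smooth, $0\le\chi_1\le1$, $\chi_1=0$ for $|x|\le1/2$, and $\chi_1=1$ for $|x|\ge1$. We define the reference velocity $\vU=\chi\vu_{0,n}$ and two barriers,
\[
\vr_-=0,\quad\vr_+=M\vr_*\ \mbox{ in case (A)},\qquad
\vr_-=\vr_+=\chi^{\frac1{\gamma-1}}\vr_{0,n}\ \mbox{ in case (B)}.
\]
In both cases $\vr_+\le M\vr_*$, and $\vr_-\le\vr_{0,n}\le\vr_+$ for $|x|\ge R$. With $h_\pm=P'(\vr_\pm)$, we have
\begin{equation}\label{d2}
|\vU|\lesssim\Pi^{1-\beta},\quad|\Grad\vU|\lesssim\Pi,\quad h_\pm\lesssim\Pi^{2-2\beta},\quad|\Grad h_\pm|\lesssim\Pi^{2-\beta}.
\end{equation}
By homogeneity, the expressions
\[
\mathcal D\vU=\beta x\cdot\Grad\vU+(1-\beta)\vU,\qquad
\mathcal Dh_\pm=\beta x\cdot\Grad h_\pm+(2-2\beta)h_\pm
\]
vanish for $|x|>R$. In $\Omega_R$ they are bounded by $C\Pi^{1-\beta}$ and $C\Pi^{2-2\beta}$, respectively.

The cut--off of the density and the \emph{truncated potential energy} are
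\begin{gather}
\vr_c=\min\{\max\{\vr,\vr_-\},\vr_+\},\qquad p_c=p(\vr_c),\qquad h_c=P'(\vr_c),\nonumber\\
H=H(\vr,x)=P(\vr)-P(\vr_c)-h_c(\vr-\vr_c)=P(\vr)-\vr h_c+p_c.\label{d3}
\end{gather}
The function $H$ is non--negative and convex in $\vr$, and it vanishes for $\vr\in[\vr_-,\vr_+]$. Its derivative $N=\partial_\vr H=P'(\vr)-h_c$ satisfies
\begin{equation}\label{d4}
\vr N-H=p(\vr)-p_c=(\gamma-1)\big(H+h_c(\vr-\vr_c)\big).
\end{equation}

\begin{Lemma}\label{LD1}
Let $z=\vr/\vr_*$, $z_c=\vr_c/\vr_*$, and $q=\max\{\gamma,2\}$. Then
\begin{gather}
\Pi z^\gamma\lesssim H\ \mbox{ if }z\ge2M,\qquad\Pi z_c^\gamma\lesssim H\ \mbox{ if }z\le z_c/2,\label{d5}\\
\Pi\big(|z-z_c|+|z^\gamma-z_c^\gamma|\big)\lesssim H+\Pi^{1-\frac1q}H^{\frac1q},\label{d6}\\
\Pi z\le\xi H+C(\xi)\Pi\ \mbox{ for any }\xi>0.\label{d7}
\end{gather}
Moreover, $\Pi^{1+q'}\in L^1(R^d)$, where $q'=q/(q-1)$.
\end{Lemma}

\begin{proof}
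We have $z_c\le M$ and $H=\gamma\Pi\int_{z_c}^z s^{\gamma-2}(z-s)\,{\rm d}s$. This gives \eqref{d5}, as well as $H\gtrsim\Pi|z-z_c|^q$ for $z\le2M$. The bounds \eqref{d6}, \eqref{d7} follow.

As for the last claim, in case (A) we have $1+q'>2>d\beta$. In case (B), either $\gamma\le2$ and $1+q'=3>3\beta$, or $2<\gamma\le3$ and $1+q'\ge5/2>3\beta$.
\end{proof}

\subsection{Approximate problem}

Let $\delta=n^{-7}$, and let $\ep=\ep_n\in(0,n^{-7})$ be chosen below. We look for $(\vr,\vu)$ such that
\begin{align}
\Div\vm+a\vr+\delta\vr^3&=0,\qquad\vm=\vr\vc-\ep\Grad\vr,\label{a1}\\
\vm\cdot\Grad\vu-(1-\beta)\vr\vu+\Grad p(\vr)&=\Div\bS(\Grad\vu)\label{a2}
\end{align}
in $\Omega_n$, with the boundary conditions
\begin{equation}\label{a3}
\vu=\vU,\qquad\vm\cdot\vn=\vr_{0,n}\,\vc\cdot\vn\quad\mbox{on }\partial\Omega_n.
\end{equation}
For large $n$ we have $\vc\cdot\vn<0$ on the whole boundary. The second condition is then the Robin condition
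\[
\ep\,\partial_{\vn}\vr+|\vc\cdot\vn|(\vr-\vr_{0,n})=0.
\]
We write $\vv=\vu-\vU$, extended by zero outside $\Omega_n$.

\begin{Proposition}[{\bf Approximate profiles}]\label{PA}
There exist $R$ and a sequence $\ep_n$ such that, for all large $n$, the problem \eqref{a1}--\eqref{a3} has a solution $\vr=\vr_n>0$, $\vu=\vu_n$ of class $W^{2,4}(\Omega_n)$. It satisfies
\begin{equation}\label{a4}
\intO{\Big[\vr|\vv|^2+H+|\Grad\vv|^2+\delta\vr^3|\vv|^2\Big]}
+\ep\int_{\{\vr>M\}}P''(\vr)|\Grad\vr|^2\dx\lesssim1,
\end{equation}
and
\begin{equation}\label{a5}
\ep\|\Grad\vr\|_{L^1(\Omega_n)}+\ep\|\Grad\vr\|_{L^2(\Omega_n)}+\delta\intO{\vr^3}\to0\quad\mbox{as }n\to\infty.
\end{equation}
\end{Proposition}

We prove it by a fixed point argument in $X=\{\vv\in C^1(\Ov\Omega_n;R^d):\ \vv|_{\partial\Omega_n}=0\}$.

Given $\vv\in X$, put $\vu=\vU+\vv$. The Robin problem for \eqref{a1} has the subsolution $0$. Any constant $K\ge\max_{\partial\Omega_n}\vr_{0,n}$ with $\delta K^2\ge\|\Div\vc\|_{L^\infty}$ is a supersolution. Hence there is a solution $0\le\vr\le K$, which belongs to $W^{2,s}$ for all finite $s$ and is positive by the strong maximum principle. It is the only non--negative solution: multiplying the equation for the difference $Z$ of two solutions by an approximation of ${\rm sgn}\,Z$, we get $a\|Z\|_{L^1}\le0$.

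Let $\mathcal T\vv$ be the solution of the Lam\'e system
\[
-\Div\bS(\Grad\mathcal T\vv)=\Div\bS(\Grad\vU)-\vm\cdot\Grad\vu+(1-\beta)\vr\vu-\Grad p(\vr),\qquad\mathcal T\vv|_{\partial\Omega_n}=0.
\]
By elliptic regularity and the uniqueness of $\vr$, the map $\mathcal T:X\to X$ is continuous and compact. In view of the Leray--Schauder theorem, it remains to estimate the solutions of $\vv=\tau\mathcal T\vv$, $0<\tau\le1$.

\subsection{Energy estimates}
\label{D3}

Let $\vv=\tau\mathcal T\vv$. We multiply this equation by $\vv/\tau$ and use \eqref{a1}. As $a-2(1-\beta)=b$ and $1/\tau\ge1$, we obtain
\begin{align}
&\intO{\Big[\frac b2\vr|\vv|^2+\frac\delta2\vr^3|\vv|^2+\mu|\Grad\vv|^2\Big]}\nonumber\\
&\quad\le\intO{\Big[p(\vr)\Div\vv+\Big(\Div\bS(\Grad\vU)-\vr\vu\cdot\Grad\vU+\vr\mathcal D\vU+\ep\Grad\vr\cdot\Grad\vU\Big)\cdot\vv\Big]}.\label{e1}
\end{align}

Next we multiply \eqref{a1} by $N$. By \eqref{d3}, the gradient of $x\mapsto H(\vr(x),x)$ equals $N\Grad\vr-(\vr-\vr_c)\Grad h_c$, and $h_c$ coincides with $h_+$ or $h_-$ wherever $\vr\ne\vr_c$. Using \eqref{d4} and $\Div\vc=\Div\vu-d\beta$, we find
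\begin{equation}\label{e2}
\Div(H\vc)+bH+(p(\vr)-p_c)\Div\vu+(\vr-\vr_c)\big(\vu\cdot\Grad h_c-\mathcal Dh_c\big)+\delta\vr^3N=\ep N\Del\vr.
\end{equation}
When \eqref{e2} is integrated, the boundary terms have a good sign. Indeed, by convexity,
\[
H\vc\cdot\vn-\ep N\partial_{\vn}\vr=|\vc\cdot\vn|\big(N(\vr-\vr_{0,n})-H\big)\ge-|\vc\cdot\vn|\,H(\vr_{0,n},x)=0.
\]
Adding the result to \eqref{e1}, we arrive at
\begin{equation}\label{e3}
b\intO{\Big[\frac12\vr|\vv|^2+H\Big]}+\mu\intO{|\Grad\vv|^2}+\mathcal Q\le\sum_{j=1}^6I_j,
\end{equation}
where
\begin{align*}
\mathcal Q&=\delta\intO{\vr^3\Big(\frac12|\vv|^2+N_+\Big)}+\ep\int_{\{\vr\ne\vr_c\}}P''(\vr)|\Grad\vr|^2\dx,\\
I_1&=\intO{\big[p_c\Div\vv-(\vr-\vr_c)\vv\cdot\Grad h_c\big]},\qquad
I_2=\intO{\Div\bS(\Grad\vU)\cdot\vv},\\
I_3&=-\intO{\big[(p(\vr)-p_c)\Div\vU+(\vr-\vr_c)\vU\cdot\Grad h_c\big]},\\
I_4&=-\intO{\vr(\vu\cdot\Grad\vU)\cdot\vv},\qquad
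I_5=\intO{\big[(\vr-\vr_c)\mathcal Dh_c+\vr\mathcal D\vU\cdot\vv\big]},\\
I_6&=\delta\intO{\vr^3(-N)_+}+\ep\intO{(\Grad\vr\cdot\Grad\vU)\cdot\vv}+\ep\int_{\{\vr\ne\vr_c\}}\Grad\vr\cdot\Grad h_c\dx.
\end{align*}

Set
\[
\mathcal E=\intO{\big[\vr|\vv|^2+H+|\Grad\vv|^2\big]}.
\]
We claim that for every $\xi>0$,
\begin{equation}\label{e4}
|I_j|\le\big(\xi+C(\xi)R^{-\frac1\beta}\big)\mathcal E+C(\xi,R),\qquad j=1,\dots,5.
\end{equation}
One integral occurs several times, namely $J=\intO{\vr|\vv|\Pi^{2-\beta}}$. Since $\vr\Pi^{4-2\beta}=\Pi^3z$, we get from \eqref{d7} that
\[
J\le\xi\intO{\vr|\vv|^2}+C(\xi)\intO{\big[\Pi^2H+\Pi^3\big]}.
\]
Thus $J$ obeys the bound \eqref{e4}, by \eqref{d1}.

\medskip
\noindent\emph{The terms $I_3$, $I_4$, $I_5$.} By \eqref{d2} and \eqref{d6}, the integrand of $I_3$ is bounded by
\[
C\Pi\big(H+\Pi^{1-\frac1q}H^{\frac1q}\big)\le(C\Pi+\xi)H+C(\xi)\Pi^{1+q'},
\]
and the last function is integrable. Further, $|I_4|\lesssim R^{-1/\beta}\mathcal E+J$. The integrand of $I_5$ vanishes outside $\Omega_R$. In $\Omega_R$ it does not exceed $\xi\vr|\vv|^2+C(\xi)\Pi(z+1)$, and we apply \eqref{d7}.

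\medskip
\noindent\emph{The terms $I_1$, $I_2$ in case {\rm (A)}.} This is where the truncation is decisive. Although $p(\vr)$ is not controlled in $L^2$, we have $0\le p_c\lesssim\Pi$ and $\Pi\in L^2(R^d)$. As $0\le\vr-\vr_c\le\vr$, an integration by parts in $I_2$ yields
\[
|I_1|+|I_2|\lesssim\|\Pi\|_{L^2(R^d)}\|\Grad\vv\|_{L^2(\Omega_n)}+J.
\]

\medskip
\noindent\emph{The terms $I_1$, $I_2$ in case {\rm (B)}.} Here $h_c=h_+$ and $\Grad p_c=\vr_c\Grad h_c$. Hence $I_1=-\intO{\vr\vv\cdot\Grad h_+}$ and $|I_1|\lesssim J$.

The part of $I_2$ over $\Omega_R$ is at most $C(R)\|\Grad\vv\|_{L^2}$ by Sobolev's inequality. For $|x|>R$, hypothesis (B) gives
\[
|\Div\bS(\Grad\vU)|\lesssim\vr_c\Pi^{2-\beta}=\frac{z_c\Pi}{|x|}.
\]
The set $\{\vr\ge\vr_c/2\}$ therefore contributes at most $CJ$. On its complement, \eqref{d5} and $\gamma\le3$ imply $\Pi z_c^3\lesssim H$. By Hardy's inequality, this set contributes at most
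\[
C\|\Grad\vv\|_{L^2}\Big(\intO{H^{\frac23}\Pi^{\frac43}}\Big)^{\frac12}\le\xi\mathcal E+C(\xi)\intR{\Pi^4}.
\]
This proves \eqref{e4}.

\medskip
\noindent\emph{The term $I_6$.} Multiplying \eqref{a1} by $\vr$, we get
\[
\intO{\Big[\ep|\Grad\vr|^2+a\vr^2+\delta\vr^4+\frac12\vr^2\Div\vc\Big]}\le\frac12\int_{\partial\Omega_n}|\vc\cdot\vn|\vr_{0,n}^2\dS.
\]
By Young's inequality,
\begin{equation}\label{e5}
\ep\|\Grad\vr\|_{L^2(\Omega_n)}^2+\frac\delta2\|\vr\|_{L^4(\Omega_n)}^4\le C(n)(1+\mathcal E),
\end{equation}
with $C(n)$ independent of $\ep$. Since $N<0$ only where $\vr\le M$, it follows that
\[
|I_6|\le C\delta n^3+C(n)\sqrt\ep\,(1+\mathcal E).
\]

\medskip
We now fix $\xi$ small and then $R$ large, so that $I_1,\dots,I_5$ are absorbed by the left--hand side of \eqref{e3}. From now on the constants may depend on $R$. Next we take $\ep_n$ so small that the last term in the bound for $I_6$ is at most $(1+\mathcal E)/n$, and that \eqref{e5} bounds the first two terms of \eqref{a5} by $(1+\mathcal E)/n$. We conclude that $\mathcal E+\mathcal Q\lesssim1$, which contains \eqref{a4}. Finally, $N\gtrsim n^{\gamma-1}$ where $\vr\ge n$, so that
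\[
\delta\intO{\vr^3}\lesssim\delta n^6+n^{1-\gamma}\mathcal Q\to0.
\]
This completes the verification of \eqref{a5}.

It remains to bound $\vv$ in $X$ for fixed $n$, uniformly in $\tau$. We know that $\vr$ and $\vu$ are bounded in $W^{1,2}\subset L^6$. We view \eqref{a1}, \eqref{a3} as the Neumann problem $\ep\Del\vr=\Div(\vr\vc)+a\vr+\delta\vr^3$ with a prescribed flux. Its $W^{1,s}$ estimates bound $\vr$ successively in $W^{1,3}$, $W^{1,5}\subset L^\infty$, and $W^{1,6}$.

Thus $\vm\cdot\Grad\vu$ is bounded in $L^{3/2}$, and the Lam\'e system bounds $\vv$ in $W^{2,3/2}\subset W^{1,3}$. Consequently, $\vu$, $\Grad\vr$ and $\vm$ are bounded in every $L^s$, $s<\infty$. Two further applications of the Lam\'e estimates bound $\vv$ in $W^{2,2}$ and in $W^{2,4}\subset C^1$. Proposition \ref{PA} is proved.

\subsection{Far field estimates}

In case (A), the bound \eqref{a4} does not tie the density to $\vr_0$. This information has to be carried in from $\partial\Omega_n$ by the equation of continuity. Put
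\[
\sigma=\frac a\beta=d-\frac2{\gamma+1},\qquad A_L=\{L<|x|<2L\}.
\]

\begin{Lemma}\label{LF}
For every $\kappa>0$,
\begin{equation}\label{f1}
\intR{\frac{|\vv_n|^2}{(1+|x|)^{2+\kappa}}}\le C(\kappa).
\end{equation}
Moreover,
\begin{equation}\label{f2}
\lim_{L\to\infty}\ \limsup_{n\to\infty}\ L^{-\sigma}\int_{A_L}|\vr_n-\vr_0|\dx=0.
\end{equation}
\end{Lemma}

\begin{proof}
For $L\ge R$, let $\varphi=|x|^{-\sigma}\min\{(|x|/L-1)_+,1\}$. The function $a\varphi+\beta x\cdot\Grad\varphi$ vanishes outside $A_L$ and is comparable to $L^{-\sigma}$ in $A_L$. Also $|\Grad\varphi|\lesssim|x|^{-d}\Pi^{1-\beta}$. By \eqref{d2}, \eqref{d7} and \eqref{a4},
\begin{equation}\label{f3}
\intO{\vr_n|\vu_n||\Grad\varphi|}\lesssim\int_{\Omega_n\setminus\Omega_L}|x|^{-d}\big(\vr_n|\vv_n|^2+H+\Pi\big)\dx\lesssim L^{-d}+L^{-\frac1\beta}.
\end{equation}

\emph{Step 1.} Testing \eqref{a1} by $\varphi$ and using \eqref{a5}, we obtain, as $n\to\infty$,
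\[
\intO{\vr_n(a\varphi+\beta x\cdot\Grad\varphi)}=\beta\int_Sr\dS+\intO{\vr_n\vu_n\cdot\Grad\varphi}+o(1).
\]
By \eqref{f3}, the mass contained in $\Omega_{2L}$ stays away from zero for a fixed large $L$.

Let $d=2$. The densities are bounded in $L^\gamma(\Omega_{2L})$ by \eqref{d5}. Denoting by $\langle\vv_n\rangle$ the mean value over $\Omega_{2L}$, we have
\[
|\langle\vv_n\rangle|\int_{\Omega_{2L}}\vr_n\dx\le\int_{\Omega_{2L}}\vr_n|\vv_n|\dx+\|\vr_n\|_{L^\gamma(\Omega_{2L})}\|\vv_n-\langle\vv_n\rangle\|_{L^{\gamma'}(\Omega_{2L})}\lesssim1.
\]
Thus $\vv_n$ is bounded in $W^{1,2}(\Omega_{2L})$, and \eqref{f1} follows from Hardy's inequality in the exterior of a disc. If $d=3$, \eqref{f1} follows from the usual Hardy inequality.

\emph{Step 2.} Let $\tilde r$ be a smooth function on $S$, and set $\tilde\vr=|x|^{-\frac2{\gamma+1}}\tilde r(x/|x|)$. By homogeneity, the difference $Z=\vr_n-\tilde\vr$ satisfies
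\[
\Div(Z\vc_n-\ep\Grad Z)+aZ=-\Div(\tilde\vr\vu_n)-\delta\vr_n^3+\ep\Del\tilde\vr
\]
away from the origin. Its boundary flux is $(\vr_{0,n}-\tilde\vr)\vc_n\cdot\vn+\ep\partial_{\vn}\tilde\vr$. We multiply the equation by $\varphi$ times a non--decreasing approximation of ${\rm sgn}\,Z$. In view of \eqref{a5} and \eqref{f3},
\begin{align*}
L^{-\sigma}\int_{A_L}|Z|\dx&\lesssim\|r-\tilde r\|_{L^1(S)}+L^{-d}+L^{-\frac1\beta}\\
&\quad+C(\tilde r)\int_{\Omega_n\setminus\Omega_L}|x|^{-d}\Big(\frac{|\vu_n|}{|x|}+|\Grad\vu_n|\Big)\dx+o(1).
\end{align*}
By \eqref{d2}, \eqref{a4}, and \eqref{f1} with $\kappa=1$, the last integral is at most $C(L^{-1/\beta}+L^{-1/2})$. We let $n\to\infty$, then $L\to\infty$, and finally $\tilde r\to r$ in $L^1(S)$.
\end{proof}

\subsection{Pressure estimates}

We now know that $\vu_n$ is bounded in $W^{1,2}_{\rm loc}$ and that $e_n=p(\vr_n)+\vr_n|\vu_n|^2$ is bounded in $L^1_{\rm loc}$. Combining \eqref{a1} and \eqref{a2}, we get
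\begin{equation}\label{p1}
\Div(\vr_n\vu_n\otimes\vc_n)+(a+\beta-1)\vr_n\vu_n+\Grad p(\vr_n)=\Div\bS(\Grad\vu_n)+\Div(\ep\vu_n\otimes\Grad\vr_n)-\delta\vr_n^3\vu_n.
\end{equation}
By \eqref{a4} and \eqref{a5},
\begin{equation}\label{p2}
\ep\vu_n\otimes\Grad\vr_n\to0\ \mbox{ in }L^s_{\rm loc}\ \mbox{ for }s<\frac d{d-1},\qquad\delta\vr_n^3\vu_n\to0\ \mbox{ in }L^1_{\rm loc}.
\end{equation}

\begin{Lemma}\label{LP}
The sequence $e_n(1+|\vu_n|)$ is bounded in $L^s_{\rm loc}(R^d)$ for some $s>1$.
\end{Lemma}

\begin{proof}
Let $0<\alpha<1$ and $\psi\in C^\infty_c(R^d)$, $\psi\ge0$. We test \eqref{p1} by $\psi(x)(x-y)|x-y|^{-\alpha}$, with $y$ in a bounded set. The gradient $\mathbb A$ of $(x-y)|x-y|^{-\alpha}$ is a symmetric matrix with eigenvalues between $(1-\alpha)|x-y|^{-\alpha}$ and $|x-y|^{-\alpha}$. Since $\gamma>1$, Young's inequality gives
\[
\big(\vr_n\vu_n\otimes\vc_n+p(\vr_n)\mathbb I\big):\mathbb A\ge\Big(\frac{1-\alpha}2e_n-C\Big)|x-y|^{-\alpha}
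\]
on the support of $\psi$. All the other terms are bounded, by \eqref{p2} and because $|x-y|^{-\alpha}\in L^s_{\rm loc}$ for $s<d/\alpha$. Consequently,
\[
\int_{|x-y|<\ell}e_n\dx\lesssim\ell^\alpha,\qquad0<\ell\le1,
\]
locally uniformly in $y$.

Let $0<\theta<1$. By H\"older's inequality, the integral of $e_n^\theta$ over the same ball is at most $C\ell^{\alpha\theta+d(1-\theta)}$. The exponent exceeds $d-2$ if $\alpha$ is close to $1$. We recall the trace inequality of Adams \cite[Chapter 7]{AH}: if $f\ge0$ and its integrals over balls of radius $\ell\le1$ are at most $K\ell^{\omega}$, with $\omega>d-2$, then $\int f\phi^2\dx\le CK\|\phi\|^2_{W^{1,2}}$ for all $\phi$ supported in a fixed ball. It follows that
\begin{equation}\label{p3}
e_n^\theta|\vu_n|^2\ \mbox{ is bounded in }L^1_{\rm loc}\ \mbox{ for every }\theta<1.
\end{equation}

The choice $\theta=\frac34+\frac1{4\gamma}$ bounds $\vr_n|\vu_n|^{7/2}$ in $L^1_{\rm loc}$. Hence $\vr_n|\vu_n|^2=(\vr_n|\vu_n|^{7/2})^{4/7}\vr_n^{3/7}$ is bounded in $L^{s_1}_{\rm loc}$ for some $s_1\in(1,\min\{\gamma,3/2\})$. Then \eqref{p1} bounds $\Grad p(\vr_n)$ in $W^{-1,s_1}_{\rm loc}$. As $p(\vr_n)$ is bounded in $L^1_{\rm loc}$, Ne\v cas' inequality bounds it in $L^{s_1}_{\rm loc}$.

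Finally, we write $e_n|\vu_n|=(e_n^\theta|\vu_n|^2)^{1/2}e_n^{1-\theta/2}$ and use \eqref{p3} with $\theta>2-s_1$.
\end{proof}

\section{Compactness of the density}
\label{P}

Passing to a subsequence, we may assume that
\[
\vu_n\to\vu\ \mbox{ weakly in }W^{1,2}_{\rm loc}\mbox{ and a.e.},\qquad\vr_n\to\vr\ \mbox{ weakly in }L^\gamma_{\rm loc}.
\]
A bar denotes a weak limit in $L^1_{\rm loc}$ along a further subsequence. We put $\vv=\vu-\chi\vu_0$ and $\vc=\vu-\beta x$. We shall use the following consequence of Egorov's theorem:
\begin{equation}\label{c0}
\begin{gathered}
\mbox{if $f_n\to f$ weakly in $L^1$, $g_n\to g$ a.e., and $f_ng_n$ is equi--integrable,}\\
\mbox{then $f_ng_n\to fg$ weakly in $L^1$.}
\end{gathered}
\end{equation}
By \eqref{c0}, \eqref{a5}, \eqref{p2} and Lemma \ref{LP}, the limit satisfies \eqref{w3}. It also satisfies \eqref{w4}, with $\Ov p=\Ov{p(\vr)}$ in place of $p(\vr)$.

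The functions $G_n=(\vr_n-2M\vr_*)_+^\gamma$ are bounded by $CH$, see \eqref{d5}. By lower semicontinuity, their weak limit $\Ov G$ and the velocity satisfy
\begin{equation}\label{c1}
\intR{\Big[\vr|\vv|^2+\Ov G+|\Grad\vv|^2+\frac{|\vv|^2}{(1+|x|)^{2+\kappa}}\Big]}<\infty\quad\mbox{for all }\kappa>0.
\end{equation}
By convexity, $(\vr-2M\vr_*)_+^\gamma\le\Ov G$.

\subsection{Effective viscous flux}

Let $T$ be a smooth, concave, non--decreasing function with $T(z)=z$ for $z\le1$ and $T(z)=2$ for $z\ge3$. Set $T_k(z)=kT(z/k)$ for integers $k>M$, and write $\Ov{T_k}=\Ov{T_k(\vr)}$. We claim that
\begin{equation}\label{c2}
\nu\Big(\Ov{T_k(\vr)\Div\vu}-\Ov{T_k}\,\Div\vu\Big)=\Ov{p(\vr)T_k(\vr)}-\Ov p\,\Ov{T_k}\ge0,\qquad\nu=2\mu\Big(1-\frac1d\Big)+\eta.
\end{equation}
The inequality holds because $p$ and $T_k$ are non--decreasing.

To prove the identity, fix $\psi\in C^\infty_c(\Omega_L)$ and put $\bm\phi_n=\Grad\Del^{-1}[1_{\Omega_L}T_k(\vr_n)]$. These fields converge to $\bm\phi=\Grad\Del^{-1}[1_{\Omega_L}\Ov{T_k}]$ weakly in $W^{1,s}(\Omega_L)$ for all finite $s$, and uniformly. We test \eqref{p1} by $\psi\bm\phi_n$, test its limit by $\psi\bm\phi$, and compare the results.

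Since $\bm\phi_n$ is a gradient, the pressure and viscous terms produce the two sides of \eqref{c2}, up to terms in which a derivative falls on $\psi$. The latter converge to their counterparts, and so do the terms of order zero. The terms in \eqref{p2} vanish in the limit.

The only remaining term is $\psi\vu_n\cdot(\vr_n\vc_n\cdot\Grad\bm\phi_n)$. By \eqref{a1} and \eqref{a5}, $\Div(\vr_n\vc_n)$ is precompact in $W^{-1,s}_{\rm loc}$ for $s>1$ close to $1$. The div--curl lemma yields $\vr_n\vc_n\cdot\Grad\bm\phi_n\to\vr\vc\cdot\Grad\bm\phi$ in distributions, and hence weakly in $L^1_{\rm loc}$ by Lemma \ref{LP}. The same lemma and \eqref{c0} allow us to multiply by $\vu_n$. This proves \eqref{c2}.

We next follow \cite{Fei}. Let $K$ be a ball. We have $\Ov p\ge p(\vr)$ and $\Ov{T_k}\le T_k(\vr)$ by convexity and concavity. Therefore
\begin{align*}
\limsup_{n\to\infty}\int_K|T_k(\vr_n)-T_k(\vr)|^{\gamma+1}\dx
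&\le\lim_{n\to\infty}\int_K\big(p(\vr_n)-p(\vr)\big)\big(T_k(\vr_n)-T_k(\vr)\big)\dx\\
&\le\int_K\Big(\Ov{p(\vr)T_k(\vr)}-\Ov p\,\Ov{T_k}\Big)\dx\\
&\lesssim\limsup_{n\to\infty}\|T_k(\vr_n)-T_k(\vr)\|_{L^2(K)},
\end{align*}
where the last step uses \eqref{c2}. It follows that
\begin{equation}\label{c3}
\sup_k\ \limsup_{n\to\infty}\|T_k(\vr_n)-T_k(\vr)\|_{L^{\gamma+1}(K)}<\infty.
\end{equation}
Both $\Ov{T_k}$ and $T_k(\vr)$ tend to $\vr$ in $L^1(K)$ as $k\to\infty$. As $\gamma+1>2$, interpolation gives
\begin{equation}\label{c4}
\Ov{T_k}-T_k(\vr)\to0\ \mbox{ in }L^2_{\rm loc}\ \mbox{ as }k\to\infty.
\end{equation}

\subsection{Renormalized equation}

Multiplying \eqref{a1} by $T_k'(\vr_n)$ and letting $n\to\infty$, we get
\[
\Div(\Ov{T_k}\vc)+F_k+a\,\Ov{\vr T_k'(\vr)}=\pi_k,\qquad F_k=\Ov{(\vr T_k'(\vr)-T_k(\vr))\Div\vc}.
\]
Here the measure $\pi_k$ is the limit of $-\ep T_k''(\vr_n)|\Grad\vr_n|^2$. Since $|T_k''|\lesssim k^{1-\gamma}P''1_{[k,3k]}$, its total mass is at most $Ck^{1-\gamma}$ by \eqref{a4}.

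The function $\Ov{T_k}$ is bounded and $\vc\in W^{1,2}_{\rm loc}$, so we may use the regularization lemma of DiPerna and Lions \cite{DL}. Let $B\in C^1[0,\infty)$ with $B'$ supported in $[0,m]$. We find that
\[
\Div(B(\Ov{T_k})\vc)+\big(\Ov{T_k}B'(\Ov{T_k})-B(\Ov{T_k})\big)\Div\vc+B'(\Ov{T_k})\Big(F_k+a\,\Ov{\vr T_k'(\vr)}\Big)
\]
is a measure of total variation at most $Ck^{1-\gamma}$. On the set $K_k=K\cap\{\Ov{T_k}\le m\}$,
\[
\|F_k\|_{L^1(K_k)}\lesssim\limsup_{n\to\infty}\|T_k(\vr_n)1_{\{\vr_n\ge k\}}\|_{L^2(K_k)}.
\]
The corresponding upper limit of the $L^1$ norms is $O(k^{1-\gamma})$. That of the $L^{\gamma+1}(K_k)$ norms is bounded uniformly in $k$, by \eqref{c3}. Thus the right--hand side vanishes as $k\to\infty$. Since $\Ov{\vr T_k'(\vr)}\to\vr$ in $L^1_{\rm loc}$, we obtain \eqref{w5}.

Consider now the convex function
\[
\Lambda_k(z)=z\int_1^z\frac{T_k(y)}{y^2}\,{\rm d}y,\qquad z\Lambda_k'(z)-\Lambda_k(z)=T_k(z).
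\]
It equals $z\log z$ for $z\le k$ and is affine for $z\ge3k$. By \eqref{w3} and an approximation near $z=0$, equation \eqref{w5} holds for $B=\Lambda_k$. On the other hand, \eqref{a1} gives
\[
\Div(\Lambda_k(\vr_n)\vc_n)+T_k(\vr_n)\Div\vc_n+a\big(\Lambda_k(\vr_n)+T_k(\vr_n)\big)\le\ep\Del\Lambda_k(\vr_n)-\delta\vr_n^3\Lambda_k'(\vr_n),
\]
and the right--hand side tends to zero in distributions. We let $n\to\infty$, subtract \eqref{w5}, and use \eqref{c2}. The difference $\mathcal S_k=\Ov{\Lambda_k(\vr)}-\Lambda_k(\vr)$ then satisfies
\[
\Div(\mathcal S_k\vc)+a\mathcal S_k\le\big(T_k(\vr)-\Ov{T_k}\big)(a+\Div\vc).
\]
By \eqref{c4} and Lemma \ref{LP}, we may send $k\to\infty$ to conclude that
\begin{equation}\label{c5}
\Div(\mathcal S\vc)+a\mathcal S\le0\ \mbox{ in }\mathcal D'(R^d),\qquad\mathcal S=\Ov{\vr\log\vr}-\vr\log\vr\ge0.
\end{equation}

\subsection{Absence of oscillations at infinity}

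Inequality \eqref{c5} cannot simply be integrated over $R^d$, because the flux $\mathcal S\vc$ may bring oscillations in from infinity. We exclude this by means of Lemma \ref{LF}.

\begin{Proposition}\label{PS}
We have $\mathcal S=0$. Consequently, $\vr_n\to\vr$ in $L^1_{\rm loc}(R^d)$.
\end{Proposition}

\begin{proof}
With $z_n=\vr_n/\vr_*$ and $z=\vr/\vr_*$, we have $\mathcal S=\vr_*(\Ov{z\log z}-z\log z)$.

\emph{Step 1.} For $|x|>R$, $\xi>0$, and $r=r(x/|x|)=\vr_0/\vr_*$, we have
\[
|z_n\log z_n-r\log r|\le\xi+C(\xi)|z_n-r|+C\,G_n/\Pi.
\]
The same holds for $z$, with $\Ov G$ in place of $G_n$. Hence
\[
L^{-\sigma}\int_{A_L}\mathcal S\dx\lesssim\xi+C(\xi)\limsup_{n\to\infty}L^{-\sigma}\int_{A_L}|\vr_n-\vr_0|\dx+L^{\frac1\beta-d}\intR{\Ov G}.
\]
Since $d\beta>1$, \eqref{f2} implies
\begin{equation}\label{c6}
L^{-\sigma}\int_{A_L}\mathcal S\dx\to0\quad\mbox{as }L\to\infty.
\end{equation}

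\emph{Step 2.} From $z_n\log z_n\lesssim1+(z_nG_n/\Pi)^{1/2}$ and $z\log z\ge-1$, we deduce
\[
\mathcal S\lesssim\vr_*+\Pi^{\beta-1}(\vr\,\Ov G)^{\frac12}.
\]
Put $\kappa=1/(\gamma+1)$ and $\mathcal F=\{|\vu|>|x|^{1-\kappa}\}$. As $\chi\vu_0$ is bounded, we have $|\vu|\le2|\vv|$ on $\mathcal F\setminus\Omega_{L_0}$ for some $L_0\ge R$. On this set $\vr_*=|x|^{-2\kappa}$ and $\Pi^{\beta-1}/|x|=\vr_*\le1$. Therefore, by \eqref{c1},
\begin{equation}\label{c7}
\int_{\mathcal F\setminus\Omega_{L_0}}\mathcal S\frac{|\vu|}{|x|}\dx\lesssim\int_{|x|>L_0}\Big[\frac{|\vv|^2}{|x|^{2+\kappa}}+\sqrt\vr\,|\vv|\,\Ov G^{\frac12}\Big]\dx<\infty.
\end{equation}

\emph{Step 3.} For $L\ge L_0$, define $\varphi=1$ in $\Omega_L$ and
\[
\varphi(x)=\exp\Big(-\int_L^{|x|}\frac{a\,{\rm d}y}{\beta y+y^{1-\kappa}}\Big)\quad\mbox{for }|x|\ge L.
\]
Then $\varphi\le C(L)|x|^{-\sigma}$. Outside $\Omega_L$ we have $(\beta|x|+|x|^{1-\kappa})|\Grad\varphi|=a\varphi$, and so
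\[
a\varphi-\vc\cdot\Grad\varphi\ge-\sigma\frac{|\vu|}{|x|}1_{\mathcal F}.
\]
We test \eqref{c5} by $\varphi$ times a cut--off function which equals $1$ in $\Omega_\ell$ and vanishes outside $\Omega_{2\ell}$. The term containing the gradient of the cut--off is at most
\[
C(L)\,\ell^{-\sigma}\int_{A_\ell}\mathcal S\dx+C\int_{\mathcal F\cap A_\ell}\mathcal S\frac{|\vu|}{|x|}\dx.
\]
By \eqref{c6} and \eqref{c7}, it vanishes as $\ell\to\infty$. We are left with
\[
a\int_{\Omega_L}\mathcal S\dx\le\sigma\int_{\mathcal F\setminus\Omega_L}\mathcal S\frac{|\vu|}{|x|}\dx.
\]
The right--hand side tends to zero as $L\to\infty$, whence $\mathcal S=0$. The strong convergence follows from the strict convexity of $z\log z$.
\end{proof}

\section{Initial data, conclusion}
\label{L}

By Proposition \ref{PS} and Lemma \ref{LP}, we have $\Ov p=p(\vr)$. Thus the profile satisfies \eqref{w3}--\eqref{w5}.

To obtain \eqref{w6}, we multiply \eqref{a2} by $\vu_n$ and \eqref{a1} by $P'(\vr_n)$. Discarding terms of a good sign, we get
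\begin{align*}
&\Div\big(E_n\vc_n+p(\vr_n)\vu_n-\bS(\Grad\vu_n)\vu_n\big)+bE_n+\bS(\Grad\vu_n):\Grad\vu_n\\
&\qquad\le\ep\Del P(\vr_n)+\frac\ep2\Div\big(|\vu_n|^2\Grad\vr_n\big).
\end{align*}
The right--hand side tends to zero in distributions by \eqref{a5}. On the left--hand side we use Lemma \ref{LP}, the a.e.\ convergence of a subsequence, and the weak lower semicontinuity of the dissipation. This gives \eqref{w6}.

We now define $\vr(t,x)$, $\vu(t,x)$ by \eqref{w2}. It remains to examine them as $t\to0$. Below, $\vr$ and $\vu$ without a time argument still denote the profile.

As $1/\beta<2\le d$, the function $|\vu_0|^2$ belongs to $L^{\gamma'}(\Omega_R)$. Together with \eqref{c1}, this gives $\vr|\vu-\vu_0|^2\in L^1(R^d)$. Since $\vr_*\le|x|^{-\frac2{\gamma+1}}$, the estimate \eqref{m1} holds at $t=1$, and then for all $t$ by scaling. In particular, $\vr|\vu-\vu_0|^2(t,\cdot)\to0$ in $L^1(R^d)$.

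Fix $L>0$ and put $\ell=t^{-\beta}L$. By scaling,
\[
\int_{\Omega_L}|\vr(t,\cdot)-\vr_0|^\gamma\dx=C(L)\,\ell^{\frac1\beta-d}\int_{\Omega_\ell}|\vr-\vr_0|^\gamma\dx.
\]
For $|x|>R$ we have $|\vr-\vr_0|^\gamma\lesssim\Ov G+\Pi^{1-\frac1\gamma}|\vr-\vr_0|$. Hence \eqref{c1} and \eqref{f2} show that
\[
\int_{A_\ell}|\vr-\vr_0|^\gamma\dx=o\big(\ell^{d-\frac1\beta}\big)\quad\mbox{as }\ell\to\infty.
\]
Summing over dyadic annuli, we find that $\vr(t,\cdot)\to\vr_0$ in $L^\gamma(\Omega_L)$. These two limits, together with scaling, also show that $E\in L^\infty(0,T;L^1(\Omega_L))$.

Finally, \eqref{c1} and \eqref{d2} yield
\[
\int_{\Omega_\ell}\big(|\Grad\vu|^2+\ell^{-2}|\vu|^2\big)\dx\le C(\kappa)\big(\ell^\kappa+\ell^{d-\frac2\beta}\big)\quad\mbox{for }\ell\ge1,\ \kappa>0.
\]
Consequently,
\[
\|\vu(t,\cdot)\|^2_{W^{1,2}(\Omega_L)}\le C(\kappa,L)\big(t^{b-1-\beta\kappa}+1\big)
\]
for small $t$. The right--hand side is integrable at $t=0$ if $\kappa<b/\beta$.

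All requirements of Definition \ref{DW} are met, and Theorem \ref{MT} is proved.

\section{Concluding remarks}
\label{C}

In two dimensions, Theorem \ref{MT} applies to all $\gamma>1$, all bounded angular densities, and all Lipschitz angular velocities. For example, it gives a self--similar expansion into vacuum of a gas initially at rest in a wedge. In three dimensions it applies to all $\gamma>1$, including the range $\gamma\le3/2$ which lies outside the existence theory of \cite{Lions,FNP}.

We do not know whether hypothesis (B) can be dropped when $d=3$ and $\gamma\le3$. In that range the initial pressure is not square integrable at infinity. Thus the work of the truncated pressure cannot be absorbed by the dissipation without some regularity of the data. The isothermal case $\gamma=1$ is not covered either, since the integrability conditions in \eqref{d1} then just fail.

Nothing is claimed about the regularity or the uniqueness of the profiles. In the incompressible case, large self--similar solutions are the starting point of the approach to non--uniqueness proposed in \cite{JS2}. It would be interesting to know whether the profiles constructed here can play the same role.

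\end{document}
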